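\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\imp}{\Rightarrow}

\begin{document}
\title[Polarized Endomorphisms and Abelian Varieties]{Polarized Endomorphisms and Quotients of Abelian Varieties in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal projective variety in positive characteristic with a separable polarized endomorphism. We prove that if $X$ is not uniruled, then it is a quasi-\'etale quotient of an abelian variety. This is the positive characteristic form of a conjecture of Nakayama and Zhang. More generally, with no hypothesis on singularities or wild ramification, we determine which quasi-\'etale polarized endomorphisms lift to abelian varieties.
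\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a normal projective variety of dimension $n\geq 1$ over an algebraically closed field $k$ of characteristic $p>0$. An endomorphism $f:X\to X$ is \emph{polarized} if $f^*H\sim qH$ for an ample Cartier divisor $H$ and an integer $q\geq 2$. Examples are provided by abelian varieties and by their quotients under finite groups acting freely in codimension $1$. Such quotients are called \emph{$Q$-abelian}. One can ask whether there are other examples that are not uniruled.

Every variety over a finite field carries a Frobenius map, so we must assume that $f$ is separable. If $X$ is not uniruled, the ramification formula then forces $f$ to be quasi-\'etale, that is, \'etale in codimension $1$. It may still ramify over the singular locus, and it may do so wildly. Our main theorem says that the only obstruction to lifting $f$ to an abelian variety is a totally invariant closed subset.

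\begin{theorem}\label{main}
For a quasi-\'etale polarized endomorphism $f$ of a normal projective variety $X$, the following conditions are equivalent.
\begin{enumerate}[(i)]
\item No nonempty closed subset $Z\neq X$ satisfies $f^{-1}(Z)=Z$.
\item There is $c>0$ such that, for all $m$, every fibre of $f^m$ has at least $cq^{mn}$ points.
\item The map $f$ lifts to an \'etale endomorphism of some quasi-\'etale cover of $X$.
\item The map $f$ lifts to a Galois quasi-\'etale cover of $X$ which is an abelian variety.
\end{enumerate}
If $X$ is not uniruled, or if $X$ is klt and $K_X$ is pseudo-effective, then every separable polarized endomorphism of $X$ is quasi-\'etale and satisfies these conditions.
\end{theorem}

We also show that the conditions are automatic for surfaces. The first example illustrates how bad the singularities can be when they hold.

\begin{example}
Let $p=2$ and $X=A/\pm1$, where $A$ is a supersingular abelian surface. Multiplication by $3$ induces an endomorphism satisfying (iv). However, $X$ is a rational surface with a nonrational singularity \cite{Kat}. So $X$ is uniruled and is not klt, although it has a smooth quasi-\'etale cover.
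\end{example}

In characteristic $0$, Fakhruddin \cite{Fak} treated smooth varieties of nonnegative Kodaira dimension. Nakayama and Zhang \cite[Conjecture 1.2]{NZ} conjectured the statement for normal non-uniruled varieties, and Greb, Kebekus and Peternell \cite[Theorem 1.21]{GKP} proved it. The klt case is in \cite{MZ}. These proofs rest on Yau's theorem and, for singular varieties, on the finiteness of local fundamental groups of klt singularities.

Cascini, Meng and Zhang \cite[Question 1.3]{CMZ} raised the problem in characteristic $p$, for varieties with $K_X$ pseudo-effective. They solved it for surfaces when $p>5$ and the Galois closure of $f$ has degree prime to $p$. For strongly $F$-regular varieties they produced a smooth quasi-\'etale cover with $c_1=0$ and $c_2\cdot H^{n-2}=0$, and they observed that in characteristic $p$ the vanishing of Chern classes does not characterize $Q$-abelian varieties. Recently Rai \cite{Rai} settled the case where $X$ is smooth of nonnegative Kodaira dimension and $\pi_1(X)$ is assumed to be virtually abelian.

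Like Rai, we show that an Albanese map is generically finite by studying the fundamental groups of its fibres. Our argument has two main parts. First, the structure theory of contraction groups \cite{GW,Reid} extracts from the iterates of $f$ an $\ell$-adic Lie quotient of $\pi_1(X_{\rm reg})$, which is nontrivial on every complete curve. (Van Limbeek \cite{vL} applied this theory to self-embeddings of discrete groups.) Second, we prove that this quotient is virtually nilpotent, by showing that $f$-invariant local systems have constant Newton polygons. This part uses Kedlaya's theorem on crystalline companions \cite{K2}, which we cite from its arXiv version.

Some hypothesis is needed in dimension $3$. The next example shows that Question 1.3 of \cite{CMZ} has a negative answer if no condition is put on the singularities.

\begin{example}
Let $X=\{F_1(x_0,x_1,x_2)=F_2(y_0,y_1,y_2)=0\}\subset\mathbb P^5$ be the join of two smooth Weierstrass cubics $E_1,E_2$; see \cite[Proposition 1.4]{GP}. It is normal and $K_X\sim0$. For $m\geq2$ prime to $p$, multiplication by $m$ on each $E_i$ is given by forms of degree $m^2$. Together these forms define a polarized endomorphism $f$ of $X$. The complement of $E_1\cup E_2$ is a $\mathbb G_m$-torsor over $E_1\times E_2$, and $f$ is \'etale on it. Both cubics are totally invariant. Near $E_1$, the variety is the product of a curve and the cone over $E_2$, so its regular locus has infinite local fundamental group. By purity this cannot happen for a $Q$-abelian variety.
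\end{example}

\begin{notation}
A \emph{cover} is a finite surjective morphism of normal varieties. By purity, a quasi-\'etale cover is \'etale over the regular locus. An open subset $Y^\circ$ of a normal projective variety is \emph{big} if it is smooth and its complement has codimension $\geq2$. A \emph{complete curve in $Y^\circ$} is a nonconstant morphism to $Y^\circ$ from a smooth connected projective curve. Fundamental groups are \'etale, homomorphisms are continuous, and \emph{the prime $\ell$ may equal $p$}. For a Weil divisor $D$ we put $\deg D=D\cdot H^{n-1}$. As $f$ is finite of degree $q^n$, we have
\begin{equation}\label{deg}
\deg f^*D=q\deg D.
\end{equation}
This needs only the numerical equivalence $f^*H\equiv qH$.
\end{notation}

\section{Fundamental Groups of Big Open Sets}

Here we collect some results that do not involve $f$. Let $Y$ be a normal projective variety of dimension $n$ over $k$, and let $Y^\circ$ be a big open subset. A general complete intersection of $n-1$ very ample divisors is a smooth curve contained in $Y^\circ$. We call it a \emph{Lefschetz curve}.

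\begin{lem}\label{lef}
If $B$ is a Lefschetz curve, then $\pi_1(B)\to\pi_1(Y^\circ)$ is surjective. In particular, $\pi_1(Y^\circ)$ is topologically finitely generated.
\end{lem}
\begin{proof}
A connected finite \'etale cover of $Y^\circ$ extends to a cover of $Y$. The preimage of $B$ is cut out by $n-1$ ample divisors on an irreducible projective variety of dimension $n$, so it is connected.
\end{proof}

The next lemma is a weak form of a theorem of Wintenberger (see \cite[\S1.2]{Win}). We include a proof.

\begin{lem}\label{local}
Let $G$ be the group of a Galois extension of $k((t))$. If $G$ is a $p$-adic Lie group and the upper ramification group $G^v$ is trivial for large $v$, then $G$ is finite.
\end{lem}
\begin{proof}
Suppose not. After a finite extension of the base, $G$ is a uniform pro-$p$ group of dimension $d\geq1$. Let $G_j$ be the subgroup of $p^j$-th powers and $K_j$ its fixed field. Let $\psi_j$ be the Herbrand function of $K_j/K_0$, so that $(G_j)^{\psi_j(v)}=G^v\cap G_j$. Put
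\[v_j=\sup\{v: G^v\cap G_j\not\subseteq G_{j+1}\}.\]
Taking $p$-th powers sends $G_j\setminus G_{j+1}$ into $G_{j+1}\setminus G_{j+2}$, so $0<v_0\leq v_1\leq\cdots$. Hence $v_{j-1}$ is the largest upper break of $K_j/K_0$, and $\psi_j$ has slope $p^{dj}$ on $[v_{j-1},\infty)$. Also $c=\lim v_j$ is finite, and $G^v=1$ for $v>c$.

Since $G_j/G_{2j}\cong(\Z/p^j)^d$, every character of $G_j/G_{j+1}$ is the $p^{j-1}$-th power of a character of $G_j/G_{2j}$. In characteristic $p$, Swan conductors satisfy $\mathrm{sw}(\chi)\geq p\,\mathrm{sw}(\chi^p)$. Applied over $K_j$, this gives $\psi_j(c)\geq p^{j-1}\psi_j(v_j)$. For $j\geq2$ it follows that $v_j<c$ and
\[p^{dj}(c-v_j)=\psi_j(c)-\psi_j(v_j)\geq(p^{j-1}-1)\,p^{dj}(v_j-v_{j-1}).\]
Thus $c-v_j\geq(1-p^{1-j})(c-v_{j-1})$. Since $\prod_{j\geq2}(1-p^{1-j})>0$, this contradicts $v_j\to c$.
\end{proof}

\begin{lem}\label{extend}
Let $P$ be $\Z_\ell$ or a torsion-free compact $p$-adic Lie group, and let $\rho:\pi_1(Y^\circ)\to P$ be a homomorphism. Let $h:Y'\to Y$ be an alteration with $Y'$ smooth and projective. Then the pullback of $\rho$ to $h^{-1}(Y^\circ)$ factors through $\pi_1(Y')$.
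\end{lem}
\begin{proof}
First let $P=\Z_\ell$ with $\ell\neq p$. The prime divisors $E_i$ in $Y'\setminus h^{-1}(Y^\circ)$ are contracted by $h$, so their numerical classes are linearly independent by the negativity lemma. By the Gysin sequence, the residues $r_i$ of $\rho$ satisfy $\sum r_i[E_i]=0$ in $H^2(Y',\Q_\ell)$. So all $r_i$ vanish, and purity applies.

Now let $P$ be $p$-adic. On a regular variety, a cover that is unramified along every curve is unramified \cite[Proposition 4.1]{KS}. As $P$ is torsion-free, it suffices to show the following: for each integral curve $C_0\subseteq Y$ meeting $Y^\circ$, the inertia groups of the normalization of $C_0$ have finite image in $P$.

Choose $n-1$ hypersurface sections whose intersection has dimension $1$ and contains $C_0$, and deform them over $k[[t]]$ to general ones. The geometric generic fibre is a Lefschetz curve $B$, say of genus $\gamma$. Every component of the total space has dimension $\geq2$, so $C_0$ lies in the closure of the generic fibre. Hence the valuation of $\overline{k((t))}$ extends to a valuation $w$ of the function field of $B$, centred at the generic point of $C_0$. Its residue field is the function field of a smooth projective curve $C_1$, finite over $C_0$.

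Take a finite quotient of $P$, of order $M$. The corresponding cover is \'etale at the centre of $w$. So the components of the induced cover of $C_1$ are the residue curves of the extensions of $w$ to the induced cover of $B$. By semistable reduction, the sum of their genera is at most the sum of the genera of the components of the latter cover. That sum is at most $M\gamma$. By the Hurwitz formula, the different over $C_1$ has degree at most $(2\gamma+2)M$.

At a ramified point with inertia group $I$, different exponent $\delta$ and largest upper break $u$, we obtain
\[\frac u2\leq\int_{-1}^{\infty}\Bigl(1-\frac1{|I^v|}\Bigr)dv=\frac{\delta}{|I|}\leq2\gamma+2.\]
This bound does not depend on the finite quotient. By Lemma \ref{local}, the inertia groups of $C_1$ have finite image in $P$, and hence so do those of $C_0$.
\end{proof}

Let $\alpha:Y\dashrightarrow A$ be the Albanese map, that is, the universal rational map to an abelian variety. Any rational map to an abelian variety is a morphism on $Y^\circ$, by Weil's extension theorem.

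\begin{lem}\label{alb}
If $\alpha$ contracts a complete curve $C$ in $Y^\circ$, then every homomorphism $\chi:\pi_1(Y^\circ)\to\Z_\ell$ vanishes on $\pi_1(C)$.
\end{lem}
\begin{proof}
Choose a generically \'etale alteration $h:Y'\to Y$ of degree $d$, with $Y'$ smooth and projective \cite{dJ}. Let $a:Y'\to\Alb(Y')$ be the Albanese morphism. The group $\pi_1(\Alb(Y'))$ is the maximal torsion-free abelian quotient of $\pi_1(Y')$ \cite[Lemma 5]{KL}. So Lemma \ref{extend} gives $h^*\chi=a^*\chi'$ for a character $\chi'$ of $\pi_1(\Alb(Y'))$.

The formula $\beta(y)=\sum_{h(y')=y}a(y')$ defines a rational map $Y\dashrightarrow\Alb(Y')$, hence a morphism on $Y^\circ$. Over a dense open set, pass to a finite \'etale cover that splits $h$. There $\beta$ is a sum of $d$ maps, each of which pulls $\chi'$ back to $\chi$. As $\Z_\ell$ is torsion-free, $\beta^*\chi'=d\chi$. Finally, $\beta$ factors through $\alpha$, so it contracts $C$.
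\end{proof}

\section{Invariant Local Systems}

We now work over a finite field and show that a local system preserved by a quasi-\'etale polarized endomorphism has small monodromy. We use three results about a smooth variety $U_0$ over a finite field. Isocrystals have coefficients in $\overline\Q_p$.

\begin{enumerate}[(A)]
\item \cite[Theorem 0.1.1]{K2}, building on \cite{Laf,Abe}. Let $W$ be a lisse $\overline\Q_\ell$-sheaf with $\ell\neq p$, or an overconvergent $F$-isocrystal. Assume that $W$ is irreducible with determinant of finite order. Then its Frobenius eigenvalues at closed points are algebraic numbers, of absolute value $1$ at every place not above $p$. For each place $\lambda$ above $p$, there is an irreducible overconvergent $F$-isocrystal with determinant of finite order whose Frobenius characteristic polynomials agree with those of $W$ through $\lambda$. The characteristic polynomials determine such a \emph{companion} up to semisimplification.
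\item (Crew, Tsuzuki; see \cite[Theorems 3.7 and 3.9]{K1}.) Continuous $p$-adic representations of $\pi_1(U_0)$ correspond to unit-root convergent $F$-isocrystals. The isocrystal is overconvergent if the representation becomes trivial on all inertia groups after a finite \'etale cover.
\item (Grothendieck, Katz; see \cite[Theorem 3.12 and Corollary 4.2]{K1}.) The Newton polygon of a convergent $F$-isocrystal equals the generic polygon on an open set. At all other points it lies above the generic polygon and has the same endpoints. If the polygon is constant, there is a filtration by convergent subobjects with isoclinic quotients.
\end{enumerate}

The passage from constant Newton polygons to finite monodromy in the next proof follows ideas of Koshikawa \cite{Kos} and Tsuzuki \cite{Tsu}.

\begin{theorem}\label{mono}
Let $X_0$, an open subset $U_0$ and an endomorphism $f_0$ be defined over a finite field $\F$. Assume that, over $\overline\F$, the variety is normal and projective, the open subset is big, and the endomorphism is quasi-\'etale and polarized. Assume also that $f_0^{-1}(U_0)\subseteq U_0$. Let $V$ be a lisse $\Q_\ell$-sheaf on $U_0$ with $f_0^*V\cong V$ on $f_0^{-1}(U_0)$. Then the geometric monodromy group of $V$ has a unipotent subgroup of finite index.
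\end{theorem}
\begin{proof}
By purity, $U_0$ and $f_0^{-1}(U_0)$ have the same fundamental group. Extend $\F$ so that the irreducible constituents of $V\otimes\overline\Q_\ell$ are geometrically irreducible. Since $f_0^*V$ and $V$ have the same length, $f_0^*$ permutes these constituents. After replacing $f_0$ by an iterate, we may assume that it fixes each of them. It suffices to prove that each constituent $W$ has finite geometric monodromy.

Class field theory on a Lefschetz curve, together with Lemma \ref{lef}, shows that $\det W$ has finite geometric monodromy. After twisting by a character of $\Gal(\overline\F/\F)$, we may assume that $\det W$ has finite order. We still have $f_0^*W\cong W$.

If $\ell=p$, pass to a finite \'etale cover on which the monodromy group is torsion-free. By Lemma \ref{extend}, the inertia groups of this cover have finite, hence trivial, image. By (B), the sheaf $W$ corresponds to an overconvergent $F$-isocrystal. So (A) applies for every $\ell$.

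Fix a place $\lambda$ above $p$, and let $\mathcal E$ be the companion. Let $J\subset U_0$ be the closed set on which its Newton polygon is not the generic one. Since $f_0^*W\cong W$, the polygons at $x$ and $f_0(x)$ agree for every closed point $x\in f_0^{-1}(U_0)$. Hence $f_0^{-1}(J)=J\cap f_0^{-1}(U_0)$. Let $D$ be the reduced divisorial part of the closure of $J$. As $f_0$ is quasi-\'etale, $f_0^*D=D$, and \eqref{deg} gives $D=0$.

After extending $\F$, we can therefore choose a Lefschetz curve $B$ disjoint from $J$. By Lemma \ref{lef}, $W|_B$ is irreducible, so its companion $\mathcal E|_B$ is irreducible. On the complete curve $B$, convergent and overconvergent $F$-isocrystals are the same. By (C), $\mathcal E|_B$ is isoclinic, and its slope is $0$ because its determinant has finite order. Using (C) again, all slopes of $\mathcal E$ vanish at every point of $U_0$.

As $\lambda$ was arbitrary, the Frobenius eigenvalues of $W$ have absolute value $1$ at every place. So they are roots of unity. They have bounded degree over $\Q_\ell$, so only finitely many occur. By Chebotarev's theorem, the character of $W$ takes finitely many values. An absolutely irreducible linear group with finitely many traces is finite, by Burnside's theorem.
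\end{proof}

\section{The Tower of Iterates}

Throughout this section, $f$ is a quasi-\'etale polarized endomorphism of $X$ and $U=X_{\rm reg}$. Then $f^{-1}(U)\subseteq U$, and $f$ is \'etale over $U$. We will construct a quasi-\'etale cover of $X$ whose Albanese map contracts no complete curve lying over $U$.

\medskip
\noindent\textbf{Contraction groups.} Let $P$ be a topologically finitely generated profinite group, and let $\varphi$ be an injective endomorphism with open image. Put
\[\Con(P)=\{x\in P:\varphi^m(x)\to1\},\qquad \Stab(P)=\bigcap_m\varphi^m(P).\]
By \cite[Theorem A]{Reid}, these subgroups are closed, $P=\Con(P)\rtimes\Stab(P)$, and $\varphi$ is an automorphism of $\Stab(P)$. The direct limit of $\Con(P)$ under $\varphi$ is a locally compact group with a contracting automorphism, and $\Con(P)$ is open in it. By \cite[Theorems A and B]{GW}, this limit is the direct product of a group of finite exponent and of unipotent algebraic groups over $\Q_{\ell'}$, for finitely many primes $\ell'$.

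Fix $\ell$. Let $R(P)$ be the set of elements of $\Con(P)$ that topologically generate a group with finite $\ell$-Sylow subgroup. It is the kernel of the projection to the $\ell$-adic unipotent factor. So $R(P)$ is a closed characteristic subgroup of $\Con(P)$, and:
\begin{enumerate}[(a)]
\item $N(P)=\Con(P)/R(P)$ is a compact open subgroup of a unipotent group over $\Q_\ell$, and $\varphi$ induces an automorphism $d\varphi$ of its Lie algebra;
\item there is $e\geq1$ such that, for all $r\in R(P)$, the closed subgroup generated by $r^e$ has order prime to $\ell$.
\end{enumerate}

\noindent\textbf{The Lie quotient.} Let $K=k(X)$, and let $K^{\rm ur}$ be its maximal extension unramified over $U$. Put $\pi=\Gal(K^{\rm ur}/K)=\pi_1(U)$. Since $f$ is quasi-\'etale, $f^*:K\to K$ extends to an automorphism $\sigma$ of $K^{\rm ur}$. The map $\varphi(x)=\sigma^{-1}x\sigma$ is the endomorphism of $\pi$ induced by $f$. It is injective, and $\varphi^m(\pi)$ is the open subgroup corresponding to the cover $f^m$.

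If $q$ is not a power of $p$, let $\ell\neq p$ be a prime dividing $q$. Otherwise let $\ell=p$. Write $\Con$, $\Stab$, $R$ and $N$ for the groups attached to $(\pi,\varphi)$ and $\ell$. Let $V$ be the Lie algebra of $N$, and let $\Ad:\pi\to\GL(V)$ be the action by conjugation. There is a natural surjection
\[\pi\longrightarrow Q:=N\rtimes\Ad(\Stab),\]
whose kernel is contained in $R\cdot\Stab$.

\begin{lem}\label{forms}
Let $U'\to U$ be a connected finite \'etale Galois cover. Then no nonzero regular $1$-form on $U'$ vanishes along a divisor, and $|\Pic(U')[p]|\leq p^n$.
\end{lem}
\begin{proof}
If a subsheaf of $\Omega^1_U$ had positive degree, then by \eqref{deg} its pullbacks under the $f^m$ would give subsheaves of $\Omega^1_U$ of unbounded degree. So all subsheaves have degree $\leq0$.

Let $\mathcal F\subseteq\Omega^1_{U'}$ be the saturation of the subsheaf generated by global forms, and let $r$ be its rank. It descends to $U$, so it has degree $\leq0$. Hence the determinant of $r$ generically independent global forms has no zeros as a section of $\det\mathcal F$. These forms are then a basis of $\mathcal F$ in codimension $1$. Since $\mathcal O(U')=k$, they span $H^0(U',\Omega^1)$ over $k$. This proves the first claim and shows that $h^0(U',\Omega^1)\leq n$.

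Finally, $d\log$ embeds $\Pic(U')[p]$ into the space of forms fixed by the Cartier operator. Such forms are independent over $k$ as soon as they are independent over $\F_p$.
\end{proof}

\begin{lem}\label{large}
For every complete curve $C$ in $U$, the image of $\pi_1(C)$ in $Q$ is nontrivial.
\end{lem}
\begin{proof}
Suppose instead that $\pi_1(C)$ maps into $R\cdot\Stab$. Let $L=\mathcal O_U(H)$, so that $\deg_CL>0$.

\emph{Case $\ell\neq p$.} Fix an isomorphism $\Z_\ell(1)\cong\Z_\ell$. The class $c_1(L)\in H^2(U,\Z/\ell^j)$ dies on the cover $f^j$. By the Hochschild--Serre sequence, it lies in the subgroup $H^2(\pi,\Z/\ell^j)$. In the limit we get $\eta\in H^2(\pi,\Z_\ell)$ with $\varphi^*\eta=q\eta$. This class defines a central extension
\[1\to\Z_\ell\to\tilde\pi\to\pi\to1,\]
and $\varphi$ lifts to an endomorphism of $\tilde\pi$ acting on $\Z_\ell$ by $q$. The lift is injective with open image. Since $\ell\mid q$, we have $\Z_\ell\subseteq\Con(\tilde\pi)$.

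The groups $\Con(\tilde\pi)$ and $\Stab(\tilde\pi)$ map onto $\Con$ and $\Stab$. The image $R_1$ of $R(\tilde\pi)$ lies in $R$, and $\Con/R_1$ is a quotient of $N(\tilde\pi)$. Thus $R/R_1$ is an $\ell$-adic analytic pro-$\ell$ group. It has finite exponent by (b), so it is finite.

The closed subgroup $R(\tilde\pi)\Stab(\tilde\pi)$ meets $\Z_\ell$ trivially. So the extension splits over the open subgroup $R_1\cdot\Stab$ of $R\cdot\Stab$. Consequently $c_1(L)$ vanishes in $H^2(C',\Z_\ell)$ for some finite \'etale cover $C'\to C$. This contradicts $\deg_CL>0$.

\emph{Case $\ell=p$.} Here $q$ is a power of $p$. Let $\mathcal P=\varinjlim\Pic(U')$, where $U'$ runs over the finite \'etale Galois covers of $U$ inside $K^{\rm ur}$. Both $\pi$ and $\sigma$ act on $\mathcal P$. In additive notation, $\sigma L=qL$. So $L_m=\sigma^{-m}L$ satisfies $q^mL_m=L$, and it is fixed by $\varphi^m(\pi)\supseteq\Stab$.

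By Lemma \ref{forms}, the torsion subgroup $\mathcal P[q^m]$ is finite, so some power $\sigma^s$ acts trivially on it. An element $x\in\Con$ acts on it in the same way as $\varphi^{sj}(x)$, for every $j$. Hence $x$ acts trivially. It follows that $x\mapsto xL_m-L_m$ is a continuous homomorphism from $\Con$ to the $p$-group $\mathcal P[q^m]$. By (b), the class $eL_m$ is fixed by $R$, and therefore by $R\cdot\Stab$. The integer $e$ does not depend on $m$.

Thus, on some connected finite \'etale Galois cover $C'\to C$ with group $G$, the class $eL_m$ gives a line bundle whose isomorphism class is $G$-invariant. The obstruction to descending it lies in $H^2(G,k^\times)$, which has no $p$-torsion. So $teL_m$ descends to $C$ for some $t$ prime to $p$. Taking degrees shows that $q^m$ divides $e\deg_CL$. This holds for all $m$, which is absurd.
\end{proof}

\noindent\textbf{Spreading out.} Choose a smooth connected affine variety $S$ over $\F_p$ and a dominant map $\operatorname{Spec}k\to S$ such that $X$, $f$, $H$, $U$ and a Lefschetz curve $B$ spread out over $S$. We may choose $S$ so that any given finite amount of further data spreads out as well, and so that all geometric fibres retain the hypotheses on these objects. Write $\mathcal U$ and $\mathcal B$ for the families. We arrange that $f^{-1}(\mathcal U)\subseteq\mathcal U$ is finite \'etale over $\mathcal U$, with complement of codimension $\geq2$ in every fibre.

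Let $G=\pi_1(\mathcal U)$, and let $\Delta$ be the image of $\pi$ in $G$. Then $G/\Delta=\pi_1(S)$ by \cite[Lemma 2]{KL}. By Lemma \ref{lef} and the homotopy sequence of the smooth proper family $\mathcal B\to S$, the group $\Delta$ is also the image of the fundamental group of any geometric fibre of $\mathcal B$. By purity, $f$ induces an endomorphism of $G$ compatible with $\varphi$. We call it $\varphi$ as well.

The covers $f^m$ extend over $\mathcal U$, so the kernel of $\pi\to\Delta$ lies in $\Stab$. Being normal, this kernel centralizes $\Con$. So $\pi\to Q$ factors through $\Delta$. Moreover, $\Con$ maps isomorphically onto $\{x\in\Delta:\varphi^m(x)\to1\}$, which is normal in $G$. Thus $\Ad$ extends to a continuous representation of $G$, with
\begin{equation}\label{ad}
\Ad(\varphi(x))=d\varphi\circ\Ad(x)\circ d\varphi^{-1}.
\end{equation}

\begin{lem}\label{unip}
The set $\pi'=\{x\in\pi:\Ad(x)\text{ is unipotent}\}$ is an open normal subgroup of $\pi$. It contains $\Con$, it satisfies $\varphi(\pi')\subseteq\pi'$, and its image in $Q$ embeds in a unipotent group over $\Q_\ell$.
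\end{lem}
\begin{proof}
By \eqref{ad}, $V$ defines a lisse sheaf on $\mathcal U$ with $f^*V\cong V$. Its geometric monodromy group on a closed fibre contains $\Ad(\Delta)=\Ad(\pi)$. By Theorem \ref{mono}, the Zariski closure of $\Ad(\pi)$ has unipotent identity component, and $\pi'$ is the preimage of this component. The group $\Con$ acts unipotently by (a), and \eqref{ad} shows that $\varphi$ preserves $\pi'$. The image of $\pi'$ in $Q$ is $N\rtimes\Ad(\Stab\cap\pi')$, which lies in a semidirect product of unipotent groups.
\end{proof}

Let $Y\to X$ be the Galois quasi-\'etale cover defined by $\pi'$, and let $Y^\circ$ be the preimage of $U$. Since $\varphi(\pi')\subseteq\pi'$, the automorphism $\sigma$ maps $k(Y)$ into itself. So $f$ lifts to a quasi-\'etale endomorphism $g$ of $Y$, polarized by the pullback $H_Y$ of $H$. Since $\pi'\varphi(\pi)\supseteq\Con\cdot\Stab=\pi$, the map $g$ is generically the base change of $f$ along $Y\to X$.

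The weight argument below is an $\ell$-adic version of Katzarkov's Hodge-theoretic argument for nilpotent fundamental groups \cite{Ktz}.

\begin{theorem}\label{curves}
The Albanese map $\alpha:Y\dashrightarrow A$ contracts no complete curve in $Y^\circ$.
\end{theorem}
\begin{proof}
Let $C$ be a complete curve in $Y^\circ$. Choose $S$ so that $Y^\circ$, $C$ and a Lefschetz curve $B'\subseteq Y^\circ$ spread out, the two curves to smooth proper families. Let $\Delta'\subseteq G$ be the image of $\pi'$. Let $\mathfrak U$ be the pro-unipotent completion of $\Delta'$ over $\Q_\ell$, and let $W_i$ be the $i$-th graded piece of its descending central series. Conjugation by the fundamental group of the model of $Y^\circ$ makes $W_i$ a representation of $\pi_1(S)$. It is a quotient of $W_1^{\otimes i}$.

Fix a closed point $s\in S$, with residue field of order $t$. The group $\Delta'$ is the image of $\pi_1(B'_{\bar s})$. So $W_1$ is a Frobenius-equivariant quotient of the rational Tate module of the Jacobian of $B'_s$. When $\ell=p$, we mean the Tate module formed with geometric points. In all cases, the Frobenius eigenvalues on it are roots of the Weil polynomial of the Jacobian. Hence the eigenvalues on $W_i$ are algebraic, of complex absolute value $t^{i/2}$.

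By Lemmas \ref{large} and \ref{unip}, the image of $\pi_1(C)$ in $\mathfrak U$ is nontrivial. It agrees with the image of $\pi_1(C_{\bar s})$. Let $i$ be the largest integer such that this image lies in the $i$-th term of the central series. We obtain a nonzero Frobenius-equivariant map from the Tate module of the Jacobian of $C_s$ to $W_i$. Comparing absolute values gives $i=1$. Thus some homomorphism $\pi_1(Y^\circ)\to\Z_\ell$ is nonzero on $\pi_1(C)$, and Lemma \ref{alb} applies.
\end{proof}

\section{Proof of the Main Theorem}

We keep $Y$, $g$ and $\alpha$ as above. By the universal property, $\alpha g=g_A\alpha$ for a morphism $g_A:A\to A$. The image of $\alpha$ generates $A$, so $g_A$ is an isogeny followed by a translation. Two lemmas prepare the equivalences. The last assertion of Theorem \ref{main} is proved in \S6.

\begin{lem}\label{abelian}
If $\alpha$ is generically finite onto its image, then $Y$ is an abelian variety.
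\end{lem}
\begin{proof}
Put $M_m=\sigma^{-m}k(Y)$ and $M_\infty=\bigcup_mM_m$. Regard $\alpha$ as a point of $A(M_0)$, and put $\alpha_m=\sigma^{-m}(\alpha)\in A(M_m)$. Then $g_A^m(\alpha_m)=\alpha_0$. For $x\in\pi'$, the difference $x(\alpha_m)-\alpha_m$ lies in the kernel of an isogeny, so it belongs to $A(k)$. It therefore depends additively on $x$. Hence $M'=M_0(\alpha_1,\alpha_2,\dots)$ is an abelian extension of $M_0$.

The degrees $[M_m:k(\alpha_m)]$ are finite and independent of $m$, so $[M_\infty:M']$ is finite. The automorphism $\sigma^{-1}$ of $M_\infty$ sends $M'$ to $M_1M'\supseteq M'$. These two fields have the same finite index, so they are equal. Thus $M'$ is stable under $\sigma^{-1}$, and $M'=M_\infty$. In particular, every $g^m$ is Galois.

The deck groups $D_m$ of the $g^m$ form an increasing sequence of subgroups of $\operatorname{Aut}(Y)$. They fix the numerical class of $H_Y$, because $(g^m)^*H_Y\sim q^mH_Y$. So the Zariski closure $\mathcal G$ of $\bigcup_mD_m$ is an algebraic group. Orbits of a connected linear subgroup of $\mathcal G$ in $Y_{\rm reg}$ are contracted by $\alpha$, so such a subgroup is trivial. By Chevalley's theorem, $\mathcal G^0$ is an abelian variety.

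A nonconstant $\mathcal G$-invariant rational function would be a pullback under $g^m$ for every $m$. By \eqref{deg}, its polar divisor would have degree at least $q^m$ for every $m$. So no such function exists, and $\mathcal G^0$ has a dense orbit by Rosenlicht's theorem. This orbit is closed. Hence $Y$ is a quotient of $\mathcal G^0$ by a subgroup scheme, and so is an abelian variety.
\end{proof}

Let $\Gamma$ be the normalization of the closure of the graph of $\alpha$ in $Y\times A$. Write $\mu:\Gamma\to Y$ and $\nu:\Gamma\to X$ for the natural maps, and let $E$ be the sum of the $\mu$-exceptional prime divisors. The finite map $g\times g_A$ induces a finite separable endomorphism $g_\Gamma$ of $\Gamma$. As $g$ and $g_\Gamma$ are finite, $g_\Gamma^{-1}(E)=E$ as sets.

\begin{lem}\label{exc}
There is an ample divisor $H_\Gamma$ with $g_\Gamma^*H_\Gamma\equiv qH_\Gamma$. Taking degrees with respect to it, we have $\deg(K_\Gamma+E)\leq0$. If $E=0$, then $Y$ is an abelian variety.
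\end{lem}
\begin{proof}
The first claim is \cite[Proposition 3.6]{MZ}, whose proof works in any characteristic. Indeed, the automorphism $q^{-1}g_\Gamma^*$ of $N^1(\Gamma)_{\mathbb R}$ preserves the pseudo-effective cone and fixes its interior point $\mu^*H_Y$. So it generates a bounded group. Averaging an ample class over the closure of this group gives an ample fixed class. We may take this class to be integral, as the eigenspace is defined over $\Q$.

Since $g_\Gamma^{-1}(E)=E$, the ramification formula gives $K_\Gamma+E=g_\Gamma^*(K_\Gamma+E)+T$ with $T\geq0$. By \eqref{deg}, $(1-q)\deg(K_\Gamma+E)=\deg T\geq0$.

Suppose that $E=0$. Then $Y^\circ$ is a big open subset of $\Gamma$. If the general fibre of $\Gamma\to A$ over its image had positive dimension, it would meet $\Gamma\setminus Y^\circ$ in codimension $\geq2$. Cutting it with general hyperplanes would give a complete curve in $Y^\circ$ contracted by $\alpha$, contrary to Theorem \ref{curves}. So Lemma \ref{abelian} applies.
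\end{proof}

\noindent\textbf{(i) $\imp$ (iv).}
\begin{proof}
Consider the map $(\nu,g_\Gamma):\Gamma\to X\times_{f,X,\nu}\Gamma$. A cover of a normal variety is universally open, so every component of the target dominates $\Gamma$. Since $g$ is generically the base change of $f$, the map is dominant, and hence surjective.

Suppose that $f(x)=\nu(y')$ with $y'\in E$. Then there is $y\in\Gamma$ with $\nu(y)=x$ and $g_\Gamma(y)=y'$, and this $y$ lies in $E$. Therefore $f^{-1}(\nu(E))=\nu(E)$. By (i) we have $E=0$, and Lemma \ref{exc} gives (iv).
\end{proof}

\noindent\textbf{(iv) $\imp$ (iii).}
\begin{proof}
The lift is a separable isogeny followed by a translation, so it is \'etale.
\end{proof}

\noindent\textbf{(iii) $\imp$ (ii).}
\begin{proof}
Let $d$ be the degree of the cover. Every fibre of the $m$-th iterate of the lift has $q^{mn}$ points. Every fibre of the cover has at most $d$ points, since $X$ is normal. So we may take $c=1/d$.
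\end{proof}

\noindent\textbf{(ii) $\imp$ (i).}
\begin{proof}
Suppose that $f^{-1}(Z)=Z$ and $\dim Z=r<n$. Let $Z_j$ be the components of dimension $r$. The preimages under $f^m$ of a general point of $Z_1$ lie on those $Z_j$ that map onto $Z_1$. By the projection formula, there are at most $q^{mr}\sum_jH^r\cdot Z_j$ of them. For large $m$ this contradicts (ii).
\end{proof}

\section{Applications}

In this section $f$ is any separable polarized endomorphism of $X$. By \eqref{deg}, its ramification divisor has degree $(1-q)\deg K_X$. So $f$ is quasi-\'etale whenever $\deg K_X\geq0$. The first two corollaries complete the proof of Theorem \ref{main}.

\begin{corollary}
If $X$ is not uniruled, then $f$ is quasi-\'etale and satisfies (iv).
\end{corollary}
\begin{proof}
By the theorem of Miyaoka and Mori \cite[Theorem II.5.8]{Kol}, a normal projective variety whose canonical divisor has negative degree is uniruled. So $\deg K_X\geq0$, and $f$ is quasi-\'etale. If $E\neq0$, then $\deg K_\Gamma<0$ by Lemma \ref{exc}. Then $\Gamma$ is uniruled, and so is $X$. Hence $E=0$, and $Y$ is an abelian variety.
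\end{proof}

\begin{corollary}
If $X$ is klt and $K_X$ is pseudo-effective, then $f$ is quasi-\'etale and satisfies (iv).
\end{corollary}
\begin{proof}
Again $f$ is quasi-\'etale. So $K_X\sim f^*K_X$, and \eqref{deg} for $g_\Gamma$ gives $\deg\nu^*K_X=0$. Since $Y\to X$ is quasi-\'etale, the $\Q$-divisor $\Theta=K_\Gamma+E-\nu^*K_X$ is supported on $E$.

A component of $E$ restricts to a divisorial valuation of $k(X)$, with some ramification index $r$ and some log discrepancy $a>0$. The different exponent is at least $r-1$, so the coefficient of this component in $\Theta$ is at least $ra>0$. But $\deg\Theta\leq0$ by Lemma \ref{exc}. Hence $E=0$.
\end{proof}

The last corollary removes both hypotheses on $p$ from \cite[Theorem 1.5]{CMZ}.

\begin{corollary}
If $X$ is a surface and $f$ is quasi-\'etale, then $f$ satisfies (iv). In particular, this holds whenever $K_X$ is pseudo-effective.
\end{corollary}
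\begin{proof}
Suppose that $Y$ is not an abelian surface, so that $E\neq0$. The Albanese morphism $\alpha:\Gamma\to A$ is nonconstant by Theorem \ref{curves}, and it is not generically finite by Lemma \ref{abelian}. By \cite[Theorem 1.2]{CMZ}, the Albanese morphism of a normal projective variety with a separable, numerically polarized endomorphism is surjective, has irreducible fibres, and satisfies $\alpha_*\mathcal O=\mathcal O$. So $A$ is an elliptic curve, and its invariant differential pulls back to a nonzero form on $Y^\circ$.

No component of $E$ lies in a fibre, because $\Gamma$ is finite over $Y\times A$. So a multiple fibre would give a divisor of zeros of this form on $Y^\circ$, contrary to Lemma \ref{forms}. Hence all fibres are integral.

The ramification divisor $\Lambda$ of $g_\Gamma$ is supported on $E$. It is nonzero, since $\Lambda\geq g_\Gamma^*E-E$. For a fibre $F$, \eqref{deg} gives $g_\Gamma^*F\equiv qF$, and hence $g_{\Gamma*}F\equiv qF$. Therefore
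\[(1-q)K_\Gamma\cdot F=\Lambda\cdot F>0.\]
So the fibres have arithmetic genus $0$, and $\Gamma$ is a $\mathbb P^1$-bundle over $A$. Its N\'eron--Severi space is spanned by $F$ and $H_\Gamma$, so $g_\Gamma^*$ acts on it by $q$. Then $\Lambda^2=(q-1)^2K_\Gamma^2=0$. This is impossible for a nonzero $\mu$-exceptional divisor.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abe} T.~Abe. Langlands correspondence for isocrystals and the existence of crystalline companions for curves. \emph{J. Amer. Math. Soc.} 31, 2018.

\bibitem{CMZ} P.~Cascini, S.~Meng, and D.-Q.~Zhang. Polarized endomorphisms of normal projective threefolds in arbitrary characteristic. \emph{Math. Ann.} 378, 2020. Numbering as in arXiv:1710.01903.

\bibitem{dJ} A.~J.~de Jong. Smoothness, semi-stability and alterations. \emph{Publ. Math. IH\'ES} 83, 1996.

\bibitem{Fak} N.~Fakhruddin. Questions on self maps of algebraic varieties. \emph{J. Ramanujan Math. Soc.} 18, 2003.

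\bibitem{GW} H.~Gl\"ockner and G.~A.~Willis. Classification of the simple factors appearing in composition series of totally disconnected contraction groups. \emph{J. Reine Angew. Math.} 643, 2010.

\bibitem{GKP} D.~Greb, S.~Kebekus, and T.~Peternell. \'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties. \emph{Duke Math. J.} 165, 2016.

\bibitem{GP} M.~Gross and S.~Popescu. Calabi--Yau threefolds and moduli of abelian surfaces I. \emph{Compositio Math.} 127, 2001.

\bibitem{Kat} T.~Katsura. On Kummer surfaces in characteristic 2. In \emph{Proceedings of the International Symposium on Algebraic Geometry (Kyoto, 1977)}, 1978.

\bibitem{KL} N.~M.~Katz and S.~Lang. Finiteness theorems in geometric classfield theory. \emph{Enseign. Math.} 27, 1981.

\bibitem{Ktz} L.~Katzarkov. Nilpotent groups and universal coverings of smooth projective varieties. \emph{J. Differential Geom.} 45, 1997.

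\bibitem{K1} K.~S.~Kedlaya. Notes on isocrystals. \emph{J. Number Theory} 237, 2022.

\bibitem{K2} K.~S.~Kedlaya. \'Etale and crystalline companions, II. arXiv:2008.13053, version of March 2026.

\bibitem{KS} M.~Kerz and A.~Schmidt. On different notions of tameness in arithmetic geometry. \emph{Math. Ann.} 346, 2010.

\bibitem{Kol} J.~Koll\'ar. \emph{Rational Curves on Algebraic Varieties}. Springer, 1996.

\bibitem{Kos} T.~Koshikawa. Overconvergent unit-root $F$-isocrystals and isotriviality. \emph{Math. Res. Lett.} 24, 2017.

\bibitem{Laf} L.~Lafforgue. Chtoucas de Drinfeld et correspondance de Langlands. \emph{Invent. Math.} 147, 2002.

\bibitem{MZ} S.~Meng and D.-Q.~Zhang. Building blocks of polarized endomorphisms of normal projective varieties. \emph{Adv. Math.} 325, 2018.

\bibitem{NZ} N.~Nakayama and D.-Q.~Zhang. Polarized endomorphisms of complex normal varieties. \emph{Math. Ann.} 346, 2010.

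\bibitem{Rai} A.~Rai. A note on varieties of non-negative Kodaira dimension with polarized self maps. arXiv:2601.17242, 2026.

\bibitem{Reid} C.~D.~Reid. Endomorphisms of profinite groups. \emph{Groups Geom. Dyn.} 8, 2014.

\bibitem{Tsu} N.~Tsuzuki. Constancy of Newton polygons of $F$-isocrystals on Abelian varieties and isotriviality of families of curves. \emph{J. Inst. Math. Jussieu} 20, 2021.

\bibitem{vL} W.~van Limbeek. Structure of normally and finitely non-co-Hopfian groups. arXiv:1710.02179, 2017.

\bibitem{Win} J.-P.~Wintenberger. Le corps des normes de certaines extensions infinies de corps locaux; applications. \emph{Ann. Sci. \'Ecole Norm. Sup.} 16, 1983.

\end{thebibliography}
\end{document}
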